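\documentclass[aps,pra,preprint,amsmath,amssymb]{revtex4-2}
\usepackage{bm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{Scalability bounds for lossy boson sampling with arbitrary interferometers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Photon loss grows with the size of a boson sampling device and can make its output classically simulatable. For an arbitrary interferometer with $N$ sources, polynomial-time simulation from loss alone was known for up to about $N^{1/2}$ surviving photons with single-photon inputs and $N^{2/3}$ with squeezed inputs, or $N^{3/4}$ when every port is squeezed. In this paper, we raise these limits to $N^{1-\gamma}$ for every $\gamma>0$. For each integer $k\ge2$, we give a polynomial-time sampler with total variation error at most $K_kN\eta^k+\varepsilon$, where $\eta$ is the transmission and $K_k$ is independent of the device size and of the interferometer. The sampler adds photons one at a time, at rates fitted to exact low-order moments. It needs no dark counts, Haar randomness, or anticoncentration, and it includes mode mismatch and nonuniform loss without further approximation. Consequently, every architecture of at least logarithmic depth with a fixed loss per layer can be simulated in polynomial time, however small that loss is.
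\end{abstract}

\maketitle

\section{Introduction}

Boson sampling is the task of reproducing the photon counts behind a linear-optical interferometer fed with single photons \cite{AA} or squeezed vacua \cite{Hamilton}. The noiseless task is believed to be classically hard. A real device loses more light as it is enlarged, so its scalability depends on how much loss a classical algorithm needs in order to keep up.

Im, Lee, Huh, and Kim \cite{Im} recently studied this question with the phase-space quasiprobability distribution (PQD) criterion of Ref.~\cite{RRC}. They obtained the simulatability condition
\begin{equation}
2\mu\eta_L(1-p_{ind})\nu+2D_c/\eta_D+\eta_Lp_{ind}(\bar t-1)\ge0 ,
\label{eq:pqd}
\end{equation}
and converted it into a mode number $M_B$ beyond which a device is classically simulatable. Here $\mu$ is the mean photon number per source, $\eta_L$ the interferometer transmission, $p_{ind}$ the indistinguishability, $\nu$ the filling fraction, $D_c$ the dark-count probability, $\eta_D$ the detector efficiency, and $\bar t$ the largest ordering parameter with a non-negative input PQD. Equation~(\ref{eq:pqd}) models mismatched photons as uniformly spread random counts. Moreover, loss helps only through its ratio to the dark counts. At $D_c=0$ the transmission cancels, and a device that violates the condition at one size violates it at all sizes.

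Bounds that rely on loss alone fall into two groups. The first group holds for every interferometer. Replacing the input by a classical state is accurate when the transmission obeys $\eta\ll N^{-1/2}$, where $N$ is the number of sources \cite{OB,GP,Qi}. For squeezed inputs, Lim \cite{LimReset} recently reached the error $O(N\eta^3)$, and reached $\eta\ll N^{-1/4}$ when all ports are squeezed. That work leaves open whether the cubic order can be passed and whether single photons admit a similar improvement. The second group truncates the output distribution at low interference order \cite{Renema}. It now gives polynomial time at any fixed $\eta<1$ for typical Haar-random interferometers \cite{GoJeong,LimFragile,AM}. Angrisani and Mhiri \cite{AM} also treat lossy circuits of logarithmic depth, provided that the lossless output is flat, meaning that its $\chi^2$ divergence from a uniform or thermal reference is polynomially bounded. These guarantees need not hold for a given structured circuit.

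In this paper, we prove the error bound $O(N\eta^k)$ for every $k$, for both input states, and for every interferometer. This answers the two questions of Ref.~\cite{LimReset} and, for pure loss, removes the flatness assumption at logarithmic depth. We then derive a scalability bound that stays finite without dark counts or mode mismatch.

Several ingredients have precedents. Photon-by-photon sampling appears in Refs.~\cite{CC,LimReset}, and the reversal of a thinning process is used in diffusion models \cite{Santos,Montanari}. Emulators built from low-order moments were proposed in Refs.~\cite{Villalonga,Dodd}. Wick products of non-Gaussian variables are standard \cite{LM}, and our diagram estimate is in the spirit of Ref.~\cite{MS}. The new step is Proposition~\ref{prop:main}, which shows that the conditional detection rates are close to low-degree polynomials, uniformly in the interferometer.

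\section{Moment-based classical simulatability of boson sampling under experimental constraints}

Consider $N$ sources at the first ports of an interferometer with $M\ge N$ modes and unitary matrix $U$. Each source emits the state $\varphi$, which is either $|1\rangle$ or a squeezed vacuum $S(r)|0\rangle$ with fixed $r>0$. Thus $\mu=1$ or $\mu=\sinh^2r$. Each photon is detected with probability $\eta$, and $p_\eta(\bm n)$ is the distribution of the counts $\bm n=(n_1,\dots,n_M)$. More general devices are reduced to this one in Sec.~\ref{sec:mismatch}.

\begin{theorem}\label{thm:main}
For every integer $k\ge2$ and $0<\varepsilon<1$, there is a classical sampler using $(kM)^{O(k)}/\varepsilon$ arithmetic operations whose output distribution $\tilde p$ satisfies
\begin{equation}
\tfrac12\|\tilde p-p_\eta\|_1\le K_kN\eta^k+\varepsilon
\label{eq:main}
\end{equation}
for all $N$, $M$, $U$, and $\eta$. Here $K_k\le\exp(c_1k^{c_2})$, where $c_1$ depends only on $\varphi$ and $c_2\ge1$ is an absolute constant.
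\end{theorem}

We set $d=2k-3$. Throughout, $K$ denotes a number bounded by $\exp[\mathrm{poly}(d)]$ that is independent of $N$, $M$, $U$, and $\eta$. Its value may change from line to line. We assume $\eta\le1/2$, since otherwise Eq.~(\ref{eq:main}) holds with $K_k=2^k$.

\subsection{The sampling procedure}

Give each photon of the lossless output an independent uniform mark in $[0,1]$, and let $\bm n(\tau)$ count the photons with marks at most $\tau$. Then $\bm n(\tau)$ has distribution $p_\tau$. The process is Markovian, because given $\bm n(\tau)$ the earlier patterns follow by independent thinning. Photons arrive in output mode $v$ at the rate
\begin{equation}
g_v(\bm n)=\frac{\E[\,n_v(1)-n_v(\tau)\mid\bm n(\tau)=\bm n\,]}{1-\tau}.
\end{equation}

To compute with these rates, we keep the lost photons. Let $a_i$ ($i\le N$) be the source modes and $b_i$ ($i\le M$) the transmitted modes before the interferometer. With $\tau=\sin^2\theta$, the state after loss is
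\begin{equation}
\Psi=R\,\Omega,\qquad R=\exp\Big[\theta\sum_{i\le N}(b_i^\dagger a_i-a_i^\dagger b_i)\Big],\qquad \Omega=|0\rangle_b\otimes\varphi^{\otimes N}.
\end{equation}
Define
\begin{equation}
\tilde b_v=\sum_{i\le M}U_{vi}b_i,\qquad \tilde a_v=\sum_{i\le N}U_{vi}a_i,\qquad \omega_v=\sum_{i\le N}|U_{vi}|^2 ,
\end{equation}
so that $\hat n_v=\tilde b_v^\dagger\tilde b_v$ and $\sum_v\omega_v=N$. Uniform loss commutes with the interferometer. Hence, for any bounded function $F$,
\begin{equation}
(1-\tau)\,\E_\tau[Fg_v]=\langle\Psi|F(\hat{\bm n})\,\tilde a_v^\dagger\tilde a_v|\Psi\rangle .
\label{eq:rate}
\end{equation}

For a list $m$ of $|m|$ output modes, with repetitions allowed, let $\tilde a_m$ and $\tilde b_m$ be the corresponding products. Put
\begin{equation}
\hat n_m=\tilde b_m^\dagger\tilde b_m,\qquad \psi_m=\tilde a_m\varphi^{\otimes N},\qquad w_m=\|\psi_m\|^2 .
\end{equation}
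Each $\hat n_m$ is a product of falling factorials of the counts, and those with $|m|\le d$ span the polynomials of degree at most $d$. The beam-splitter relations give
\begin{equation}
\tilde b_m\Psi=(\tan\theta)^{|m|}\,\tilde a_m\Psi=(\sin\theta)^{|m|}R\,(|0\rangle_b\otimes\psi_m).
\label{eq:bs}
\end{equation}
It follows that
\begin{equation}
\E_\tau[n_m]=\tau^{|m|}w_m,\qquad \E_\tau[n_mg_v]=\tau^{|m|}w_{(m,v)} .
\label{eq:moments}
\end{equation}
For single photons, $w_m$ is a sum of $\binom N{|m|}$ squared moduli of permanents of order $|m|$. For squeezed inputs it is one hafnian of order $2|m|$.

Let $q_v$ be a least-squares approximation to $g_v$ under $p_\tau$ among polynomials of degree at most $d$. Its normal equations involve only the moments (\ref{eq:moments}) up to order $2d$, so $q_v$ can be found in $(dM)^{O(d)}$ operations. For rational data, exact elimination keeps the bit cost polynomial regardless of conditioning. The accuracy of the fit is controlled by the following statement, proved in Sec.~\ref{sec:approx}.

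\begin{proposition}\label{prop:main}
For every $U$, $v$, and $\tau\le1/2$,
\begin{equation}
\big(\E_\tau|g_v-q_v|^2\big)^{1/2}\le K\omega_v\,\tau^{(d+1)/2}.
\label{eq:prop}
\end{equation}
\end{proposition}

The sampler starts from $\bm n=0$ and makes $J$ steps of size $\Delta=\eta/J$. At step $j=0,\dots,J-1$, it computes the $q_v$ for $\tau=j\Delta$ and sets $s_v=\Delta\max\{q_v(\bm n),0\}$. It then adds one photon to mode $v$ with probability $\tilde s_v=s_v/\max\{1,\sum_us_u\}$, and otherwise adds none.

To bound its error, let $\bm\xi$ be the true increment in one step and $|\bm\xi|$ its total photon number. Conditioned on $\bm n$, let $\pi_v$ be the probability that $\bm\xi$ is a single photon in mode $v$, and let $h=\E[|\bm\xi|(|\bm\xi|-1)\mid\bm n]$. Since $\E[\xi_v\mid\bm n]=\Delta g_v$, we have $\pi_v\le\Delta g_v$ and $\sum_v(\Delta g_v-\pi_v)\le h$. Also,
\begin{equation*}
\sum_v|\tilde s_v-s_v|=\Big(\sum_vs_v-1\Big)_+\le\sum_v|s_v-\pi_v| .
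\end{equation*}
The true and simulated steps therefore differ in total variation by at most
\begin{equation}
\sum_v|\tilde s_v-\pi_v|+h\le2\Delta\sum_v|q_v-g_v|+3h .
\label{eq:step}
\end{equation}
Couple the two chains until they first disagree. The total error is at most the sum over steps of Eq.~(\ref{eq:step}), averaged under the \emph{true} distribution. Now $\E h\le\Delta^2\E|\bm n(1)|^2=O(\Delta^2N^2)$, so Eq.~(\ref{eq:prop}) bounds this sum by
\begin{equation}
2KN\eta^{(d+3)/2}+O(N^2/J).
\end{equation}
Choosing $J=O(N^2/\varepsilon)$ proves Theorem~\ref{thm:main}.

\subsection{Polynomial approximation of the detection rates}\label{sec:approx}

An anti-Hermitian operator that commutes with the counts contributes nothing to the real part of an expectation value such as Eq.~(\ref{eq:rate}). We will show that $\tilde a_v^\dagger\tilde a_v$ acts on $\Psi$, up to a small vector, as such an operator plus a polynomial in the counts. Three ingredients are needed. Their proofs are given in the Supplementary Material.

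First, we must divide by $w_m$, which can be arbitrarily small for single photons because a source cannot emit twice. We confine this effect to short lists called clusters.

\begin{lemma}\label{lem:cluster}
There is a family of nonempty lists $C$ with $|C|\le d$ and $w_C>0$, called clusters, with the following properties.

(i) Fix a length, a nonempty set of positions, and the modes at those positions. For a cluster $C$ with these data, let $C'$ be the list at the other positions. Then $\sum_Cw_{C'}\le K$.

(ii) Every list $m$ with $|m|\le d$ and $w_m>0$ can be partitioned into clusters so that $z_m:=\prod_Cw_C\le2w_m$.
\end{lemma}

We fix one such partition for each multiset $m$.

Second, we need operators on the sources with controlled coefficients. Choose the basis $\varphi_j=S(r)|j\rangle$ for squeezed inputs, and $(\varphi_0,\varphi_1,\varphi_2,\varphi_3,\dots)=(|1\rangle,|0\rangle,|2\rangle,|3\rangle,\dots)$ for single photons. Let $V$ be the span of $\varphi_0,\dots,\varphi_{d+2}$. A source in a state orthogonal to $\varphi_0=\varphi$ is called excited.

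A \emph{letter} is one of the operators $1-|\varphi_0\rangle\langle\varphi_0|$ or $|\varphi_j\rangle\langle\varphi_l|$, with $j,l\le d+2$ and $(j,l)\ne(0,0)$. Every letter has zero mean in $\varphi$. A \emph{word} is a product of letters on distinct sources, the empty word being the identity. For a linear combination $Y$ of words, $\|Y\|_{\rm c}$ is the Euclidean norm of its coefficients, and its length is that of its longest word. All lengths below are $O(d^3)$, and $K$ absorbs the dependence on them.

\begin{lemma}\label{lem:source}
Let $\psi,\phi\in V^{\otimes N}$ have at most $d$ and $e$ excited sources, respectively, with $\|\psi\|=1$. There is a combination of words $Y$, of length at most $e+5d^2$, such that $Y\psi=\phi$, $\|Y\|_{\rm c}\le K\|\phi\|$, and $Y+Y^\dagger$ is a real multiple of the identity.
\end{lemma}

Third, we combine these operators with the counts. Plain products would contain partial averages that grow with $N$, so we use Wick products. Let $O$ be a word, and call the clusters of $m$ and the letters of $O$ \emph{factors}. For a set $A$ of factors, let $m_A$ be the union of its clusters and $O_A$ the product of its letters. Define
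\begin{equation}
W_A=\frac{\hat n_{m_A}O_A}{\prod_{C\in A}(\tan\theta)^{|C|}\sqrt{w_C}},\qquad \mathsf m(A)=\langle\Psi|W_A|\Psi\rangle .
\end{equation}
Since $\mathsf m(\emptyset)=1$, the function $\mathsf m$ has an inverse $\mathsf m^{-1}$ under the convolution $(f*f')(A)=\sum_{B\subseteq A}f(B)f'(A\setminus B)$. This inverse is a polynomial in the values of $\mathsf m$. The Wick product is
\begin{equation}
\mathcal W_m(O)=\sum_A\mathsf m^{-1}(A^c)\,W_A ,
\end{equation}
extended linearly to combinations of words. It commutes with the counts and satisfies $\mathcal W_m(Y)^\dagger=\mathcal W_m(Y^\dagger)$. The operator $\mathcal W_m(1)$ is a real polynomial of degree at most $|m|$ in the counts.

By Eq.~(\ref{eq:bs}),
\begin{equation}
W_A\Psi=\frac{\tilde b_{m_A}^\dagger O_A\,\tilde a_{m_A}\Psi}{\prod_{C\in A}\sqrt{w_C}} .
\label{eq:WA}
\end{equation}
Thus $\mathsf m(A)$ is smooth at $\theta=0$, where it vanishes for $A\ne\emptyset$. Consequently,
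\begin{equation}
\mathcal W_m(Y)\Psi\big|_{\theta=0}=z_m^{-1/2}\;\tilde b_m^\dagger|0\rangle_b\otimes Y\psi_m .
\label{eq:lead}
\end{equation}

\begin{lemma}\label{lem:wick}
Let the $Y_m$ be independent of $\theta$, with $m$ ranging over multisets with $|m|\le d$ and $w_m>0$. For $0\le\theta\le\pi/4$ and $0\le l\le d+1$,
\begin{equation}
\Big\|\partial_\theta^l\,R^\dagger\sum_m\mathcal W_m(Y_m)\Psi\Big\|\le K\Big(\sum_m\|Y_m\|_{\rm c}^2\Big)^{1/2}.
\end{equation}
\end{lemma}

Finally, we prove Proposition~\ref{prop:main} by cancelling one power of $\theta$ at a time. If $\omega_v=0$, then $g_v=0$ and there is nothing to prove. Otherwise put $X_0=\tilde a_v^\dagger\tilde a_v/\omega_v$. For $j=0,\dots,d+1$, we construct operators $X_j(\theta)$ with three properties.

(a) $X_j$ is a finite combination of $X_0$ and of operators $\hat n_mO$, with coefficients smooth in $\theta$ and words of length at most $8jd^2$.

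(b) The Hermitian part of $X_j$ is $X_0-q(\hat{\bm n})$, where $q$ is a real polynomial of degree at most $d$ that may depend on $\theta$.

(c) The derivatives of $\Xi_j=R^\dagger X_j\Psi$ of orders $0,\dots,d+1$ are bounded by $K$ on $[0,\pi/4]$. Those of order less than $j$ vanish at $\theta=0$.

For $j=0$, put $a=\tilde a_v/\sqrt{\omega_v}$ and $b=\sum_{i\le N}U_{vi}b_i/\sqrt{\omega_v}$. Then
\begin{equation*}
\Xi_0=(\cos^2\theta\,a^\dagger-\sin\theta\cos\theta\,b^\dagger)\,a\,\Omega .
\end{equation*}
Property (c) follows from $\|a\Omega\|^2=\mu$ and $\|a^2\Omega\|^2\le3\mu^2+\mu$.

Suppose that $X_j$ has been constructed, with $j\le d$. Write $\Xi_j=\theta^j\Phi+O(\theta^{j+1})$, so that $\|\Phi\|\le K$. Since $R\to1$ as $\theta\to0$, the vector $\Phi$ is also the $j$th Taylor coefficient of $X_j\Psi$.

The Taylor coefficient of $\Psi$ of order $l\le j$ has at most $l$ transmitted photons and at most $l$ excited sources, each in the span of $\varphi_0,\dots,\varphi_d$. The operator $X_j$ commutes with the counts, $X_0$ maps such source states into $V^{\otimes N}$, and letters preserve $V$. Therefore
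\begin{equation}
\Phi=\sum_{|m|\le j}\tilde b_m^\dagger|0\rangle_b\otimes\phi_m,\qquad \sum_m\|\phi_m\|^2\le\|\Phi\|^2 ,
\end{equation}
where the sum is over multisets and $\phi_m\in V^{\otimes N}$ has at most $8jd^2+d+2$ excited sources. If $w_m=0$, then Eq.~(\ref{eq:bs}) shows that $\Psi$ has no component with count pattern $m$, for any $\theta$. The same holds for $X_j\Psi$, so $\phi_m=0$.

For $w_m>0$, apply Lemma~\ref{lem:source} with $\psi=\psi_m/\sqrt{w_m}$ and $\phi=\sqrt{z_m/w_m}\,\phi_m$, and call the result $Y_m$. Lemma~\ref{lem:cluster}(ii) gives $\|Y_m\|_{\rm c}\le K\|\phi_m\|$. Set
\begin{equation}
X_{j+1}=X_j-(\tan\theta)^j\sum_m\mathcal W_m(Y_m).
\end{equation}
The new coefficients are smooth because $|m|\le j$, and the word length grows by at most $5d^2+d+2\le8d^2$. This gives (a). Property (b) holds because $Y_m+Y_m^\dagger$ is a real scalar. By Eq.~(\ref{eq:lead}), the subtracted term cancels $\theta^j\Phi$, and Lemma~\ref{lem:wick} bounds its derivatives. This gives (c). Each of the $d+1$ steps multiplies the bound by at most $K$, so the final bound is again of the form $K$.

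Taylor's theorem now gives $\|X_{d+1}\Psi\|\le K\theta^{d+1}\le K\tau^{(d+1)/2}$. For any bounded real $F$, Eq.~(\ref{eq:rate}) and property (b) yield
\begin{equation}
\E_\tau\Big[F\Big(\frac{1-\tau}{\omega_v}\,g_v-q\Big)\Big]
=\mathrm{Re}\,\langle F(\hat{\bm n})\Psi|X_{d+1}\Psi\rangle
\le K\tau^{(d+1)/2}\,(\E_\tau F^2)^{1/2}.
\end{equation}
Taking the supremum over $F$ shows that the polynomial $\omega_vq/(1-\tau)$ satisfies Eq.~(\ref{eq:prop}). The least-squares polynomial does at least as well, which completes the proof.

\subsection{Analysis of mode mismatch}\label{sec:mismatch}

Let a device have an arbitrary transfer matrix $\bm L$, including detector efficiencies, with $\|\bm L\|^2\le\eta$ in operator norm. Let source $i$ emit into a normalized internal mode $\zeta_i$, such as a wave packet, on which the optics does not act. The $\zeta_i$ span at most $N$ dimensions.

The vectors $e_i\otimes\zeta_i$ are orthonormal. The matrix with columns $(\bm Le_i)\otimes\zeta_i$ is therefore $\sqrt\eta$ times a contraction with at most $MN$ rows. Appending $N$ rows makes this contraction an isometry, which we complete to a unitary $U$. The actual data are obtained from $p_\eta$ by discarding the appended modes, summing over the internal index, adding dark counts, and thresholding if the detectors are on-off. None of these operations increases total variation distance.

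Theorem~\ref{thm:main} therefore holds, with the same error bound and the same form of the cost, for nonuniform loss and arbitrary overlaps. Mismatched photons are not replaced by a random-count background.

For single photons, mismatch also strengthens the bound. In the equal-overlap model of Ref.~\cite{Im}, $\zeta_i=\sqrt{p_{ind}}\,e_0+\sqrt{1-p_{ind}}\,e_i$. The optics and the detection conserve the photon number in each private internal mode $e_i$. Each photon is thus in the common mode with probability $p_{ind}$ and in its private mode otherwise, as in Ref.~\cite{Moylett}. We first select the photons that are private and survive the uniform loss $\eta$, and route them independently. Conditioned on this selection, the other sources are independent lossy photons in the common mode, with transmission
\begin{equation}
\eta_{\rm eff}=\frac{\eta\,p_{ind}}{1-\eta+\eta\,p_{ind}} .
\label{eq:eff}
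\end{equation}
Equation~(\ref{eq:main}) then holds with $\eta_{\rm eff}$ in place of $\eta$.

\section{Scalability bounds of boson sampling and performance estimation}

Suppose that $\eta=O(N^{-\gamma})$ for some $\gamma>0$, and fix $a>0$. Choosing $k\ge(a+1)/\gamma$ and $\varepsilon=N^{-a}$ in Theorem~\ref{thm:main} gives the error $O(N^{-a})$ in polynomial time. The mean detected photon number may be of order $N^{1-\gamma}$. By Eq.~(\ref{eq:eff}), the same conclusion holds for single photons at any fixed $\eta<1$ if $p_{ind}=O(N^{-\gamma})$.

The growth bound on $K_k$ covers even slower decay. Let $\beta=1-1/(2c_2)$ and $\eta\le\exp[-(\ln N)^\beta]$. With $k=\lceil(a+2)(\ln N)^{1-\beta}\rceil$ we have $K_k=N^{o(1)}$, and the error $O(N^{-a})$ is reached in quasipolynomial time.

\subsection{Architecture-level bounds}

Following Ref.~\cite{Im}, let each of $\mathcal D(M)$ layers have transmission at most $\eta_0<1$, so that $\eta\le\eta_0^{\mathcal D(M)}$. Connecting every input to every output with two-mode elements requires $\mathcal D(M)\ge\log_2M$. Hence $\eta\le M^{-\gamma}$ with $\gamma=\log_2(1/\eta_0)$. For any $k\ge2$ with $k\gamma>1$, the device can be sampled with error at most $2\varepsilon$, in $(kM)^{O(k)}/\varepsilon$ operations, whenever
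\begin{equation}
M\ge M_B^{(k)}:=\Big\lceil(K_k/\varepsilon)^{1/(k\gamma-1)}\Big\rceil .
\label{eq:MB}
\end{equation}
This bound is finite for every $\eta_0<1$. It does not depend on $D_c$, $p_{ind}$, $\nu$, or the settings of the beam splitters and phase shifters.

For the universal and Jiuzhang-type models of Ref.~\cite{Im}, with depths $M$ and $\sqrt M$, the square-root bounds already imply asymptotic simulatability. The new case is logarithmic depth, as in the fast Fourier transform (FFT) architecture. Table~\ref{tab:compare} compares the loss-only guarantees for it.

\begin{table}[h]
\caption{Polynomial-time simulation from loss alone. The last column gives the admissible transmission per layer at depth $\log_2M$ and fixed filling fraction. The Gaussian result of Ref.~\cite{AM} takes $N=M$.}
\label{tab:compare}
\begin{ruledtabular}
\begin{tabular}{llll}
Reference & Input & Interferometer & Layer transmission\\ \hline
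\cite{OB,GP,Qi} & both & any & $\eta_0<2^{-1/2}\simeq0.71$\\
\cite{LimReset} & squeezed & any & $\eta_0<2^{-1/3}\simeq0.79$\\
\cite{LimReset} & squeezed, $N=M$ & any & $\eta_0<2^{-1/4}\simeq0.84$\\
\cite{AM} & both & flat lossless output & $\eta_0<1$\\
This work & both & any & $\eta_0<1$
\end{tabular}
\end{ruledtabular}
\end{table}

The result also bears on the metrics of Ref.~\cite{Im}. Take an FFT device with $D_c=0$, $p_{ind}=1$, and $1/2<\eta_0<1$. Equation~(\ref{eq:pqd}) is never satisfied, the boson sampling score grows as $M^{1-\gamma}$, and the boson sampling volume is unbounded. Nevertheless, the device can be simulated in polynomial time. Reference~\cite{Im} cautions that a large volume does not certify an advantage, and this family shows that even an unbounded volume does not imply superpolynomial sampling cost.

\subsection{Relation to Gaussian boson sampling experiments}

Our bound concerns scaling. We have not optimized $K_k$, and the degree of the running time grows as $1/\gamma$. At fixed transmission and large $N$, Eq.~(\ref{eq:main}) is trivial. In particular, it says nothing about Jiuzhang 4.0, whose overall efficiency is about $0.5$ \cite{Liu}.

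The earlier methods remain stronger in their own domains. The PQD sampler is exact and works at constant transmission when random counts are frequent enough. The samplers of Refs.~\cite{GoJeong,LimFragile,AM} work at constant transmission for typical Haar-random circuits. The sampler of Ref.~\cite{LimReset} is much cheaper than ours at $k=3$.

\section{Conclusion}

We have shown that lossy boson sampling with single photons or squeezed vacua can be approximated in polynomial time to any fixed order in the transmission, with an error proportional to the number of sources and uniform over interferometers. Any power-law decay of the transmission therefore permits classical simulation at inverse-polynomial error. This gives a finite scalability bound for every fully connected architecture with a fixed loss per layer, even with noiseless detectors and perfectly matched photons. Whether some structured interferometer remains hard to simulate at a small constant transmission is still open.

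\section*{Supplementary Material}

\subsection*{I. Clusters: proof of Lemma~\ref{lem:cluster}}

Equip polynomials in $x_1,\dots,x_N$ with the Fock norm, in which monomials are orthogonal and $\|\prod_ix_i^{k_i}\|^2=\prod_ik_i!$. We use Bombieri's inequality \cite{BBEM}, which in this normalization states that $\|ff'\|\ge\|f\|\|f'\|$ for homogeneous polynomials $f$ and $f'$.

\emph{Squeezed inputs.} The clusters are the single modes with $w_v=\mu\omega_v>0$. Property (i) is immediate, since $w_\emptyset=1$. Write $a_i=\cosh r\,h_i-\sinh r\,h_i^\dagger$, where $h_i$ is the annihilation operator with $h_i\varphi=0$. The component of $\psi_m$ with $|m|$ quanta of the $h_i$ is
\begin{equation*}
(-\sinh r)^{|m|}\prod_{v\in m}\Big(\sum_{i\le N}U_{vi}h_i^\dagger\Big)\varphi^{\otimes N}.
\end{equation*}
Bombieri's inequality gives $w_m\ge\prod_{v\in m}w_v$, which is (ii).

\emph{Single photons.} Identify the state in which the sources in a set $S$ are empty with the monomial $\prod_{i\in S}x_i$. Let $f\bullet f'$ be the product with all terms containing a square deleted. Then $\psi_{(m,m')}=\psi_m\bullet\psi_{m'}$. For homogeneous square-free polynomials of total degree at most $d$, each coefficient of $f\bullet f'$ is a sum of at most $2^d$ products. Hence
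\begin{equation}
\|f\bullet f'\|^2\le2^d\|f\|^2\|f'\|^2 .
\tag{S1}
\end{equation}

Let $Q_i$ keep the terms containing $x_i$. For $w_m>0$ define
\begin{equation*}
\rho_m(i)=\|Q_i\psi_m\|^2/w_m,\qquad \mathrm{ov}(m,m')=\sum_i\rho_m(i)\rho_{m'}(i).
\end{equation*}
Note that $\sum_i\rho_m(i)=|m|$. Put $\delta=1/(d^2d!)$. A list $C$ with $|C|\le d$ and $w_C>0$ is a cluster if $|C|=1$, or if its positions can be split into two clusters $C_1,C_2$ with $\mathrm{ov}(C_1,C_2)\ge\delta$.

Let $\Gamma=4^{d+1}d/\delta$. We claim that, for every $i$ and $l\le d$,
\begin{equation}
\sum_{|C|=l}w_C\rho_C(i)\le\Gamma^{l-1},
\tag{S2}
\end{equation}
where the sum is over clusters. For $l=1$ this is $\sum_v|U_{vi}|^2=1$. Whenever Eq.~(S2) holds at length $l$, it implies for any cluster $C_1$ that
\begin{equation}
\sum_{|C_2|=l,\ \mathrm{ov}(C_1,C_2)\ge\delta}w_{C_2}
\le\frac1\delta\sum_i\rho_{C_1}(i)\sum_{|C_2|=l}w_{C_2}\rho_{C_2}(i)
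\le\frac d\delta\,\Gamma^{l-1}.
\tag{S3}
\end{equation}
The identity $Q_i(f\bullet f')=Q_if\bullet f'+f\bullet Q_if'$ and Eq.~(S1) give
\begin{equation*}
w_C\rho_C(i)\le2^{d+1}w_{C_1}w_{C_2}\,[\rho_{C_1}(i)+\rho_{C_2}(i)].
\end{equation*}
There are at most $2^d$ splittings of the positions. Applying Eqs.~(S2) and (S3) at the smaller lengths bounds the sum at length $l$ by $4^{d+1}(d/\delta)\Gamma^{l-2}=\Gamma^{l-1}$. This proves the claim by induction.

We prove (i) by a similar induction, with the bound $\Gamma^{l-1}$ at length $l$. For $l=1$ the sum is at most $w_\emptyset=1$. For $l>1$, fix a splitting into $C_1$ and $C_2$, and use $w_{C'}\le2^dw_{C_1'}w_{C_2'}$. If the fixed positions meet both parts, apply the induction hypothesis to both. If they meet only $C_1$, then $C_2'=C_2$. In that case, sum over $C_2$ by Eq.~(S3) and then over $C_1$ by the hypothesis. The total is at most $4^d(d/\delta)\Gamma^{l-2}\le\Gamma^{l-1}$.

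For (ii), note that all sublists of $m$ have positive weight. Start from single modes, and merge two clusters whenever their overlap is at least $\delta$. At the end, all pairwise overlaps are below $\delta$. The ordinary product of the normalized polynomials $\psi_C/\sqrt{w_C}$ has norm at least one by Bombieri's inequality.

Write each of these polynomials as $|C|!^{-1/2}\sum_IT_C(I)x_I$, where $x_I$ is the product of the variables labelled by the tuple $I$. The tensor $T_C$ is symmetric, has unit norm, and vanishes on repeated labels. The terms of the product that contain a square come from the part of $\bigotimes_CT_C$ with a repeated label. That part has squared norm at most the sum of the pairwise overlaps, which is at most $d^2\delta/2$. Since $\|\sum_IT(I)x_I\|^2\le d!\,\|T\|^2$, these terms have squared norm at most $1/2$. The square-free part, which is $\psi_m/\sqrt{z_m}$, therefore has squared norm at least $1/2$.

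\subsection*{II. Source operators: proof of Lemma~\ref{lem:source}}

We first show that $\|YY'\|_{\rm c}\le K\|Y\|_{\rm c}\|Y'\|_{\rm c}$. A product of two letters on one source is a combination of the identity and at most one letter, with coefficients $0$ or $\pm1$. Fix the two letter sequences, the relative order and coincidences of their source labels, and the term chosen at each coincidence. There are at most $K$ such cases. In each case, the new coefficient array is a product of the two old arrays, summed over the shared labels at which the identity was chosen. The Cauchy--Schwarz inequality bounds its norm by the product of the two norms.

For $\chi\in V^{\otimes N}$, let $\mathsf E(\chi)$ be the combination of words in the letters $|\varphi_j\rangle\langle\varphi_0|$ with $\mathsf E(\chi)\psi_\emptyset=\chi$, where $\psi_\emptyset=\varphi^{\otimes N}$. Then $\|\mathsf E(\chi)\|_{\rm c}=\|\chi\|$. If $u$ is a unit vector with exactly $l\ge1$ excited sources, the operator $\mathsf E(u)\mathsf E(u)^\dagger$ preserves the number of excited sources. It annihilates vectors with fewer than $l$ of them, and it acts as $|u\rangle\langle u|$ on vectors with exactly $l$.

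Let $\chi$ have at most $d$ excited sources. For $l=1,\dots,d$ in turn, apply $1-\mathsf E(u_l)\mathsf E(u_l)^\dagger$, where $u_l$ is the normalized $l$-excitation component of the current vector. Skip the step if that component is zero. Step $l$ removes this component and leaves the lower ones unchanged. The product $P_\chi$ of these operators has length at most $d(d+1)$ and satisfies
\begin{equation*}
P_\chi\chi=\langle\psi_\emptyset|\chi\rangle\psi_\emptyset,\qquad P_\chi^\dagger\psi_\emptyset=\psi_\emptyset,\qquad \|P_\chi\|_{\rm c}\le K .
\end{equation*}

Take $\chi_1=\mathsf E(\phi)^\dagger\psi$ and $\chi_2=\mathsf E(\psi)^\dagger\psi$, and set
\begin{equation*}
Y_0=\mathsf E(\phi)P_{\chi_1}^\dagger P_{\chi_2}\mathsf E(\psi)^\dagger .
\end{equation*}
Then $Y_0\psi=\phi$ and $Y_0^\dagger\psi=\langle\phi|\psi\rangle\psi$. The length of $Y_0$ is at most $e+2d(d+1)+d\le e+5d^2$. The operator $Y=Y_0-Y_0^\dagger+\langle\phi|\psi\rangle$ has all the required properties.

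\subsection*{III. Wick products: proof of Lemma~\ref{lem:wick}}

Group the pairs $(m,O)$ by the lengths of their clusters and by their sequence of letters. There are at most $K$ groups. Within a group, each factor carries an index $\alpha_f$, which is a cluster or a source, and different pairs have different index tuples $\alpha$. It suffices to bound $R^\dagger\sum_\alpha T(\alpha)\mathcal W(\alpha)\Psi$ and its derivatives by $K\|T\|$, where $\|T\|$ is the Euclidean norm of an arbitrary coefficient array.

\emph{Step 1: expansion into legs.} Site $i$ consists of the mode $b_i$ and, for $i\le N$, the mode $a_i$. We expand Eq.~(\ref{eq:WA}) into single-site operators, called legs, each carrying a site label. A letter is one leg, whose label equals its index.

For a list $C$ and a tuple $H\in\{1,\dots,N\}^{|C|}$, let $\Lambda_C(H)=\mathrm{per}(U_{C,H})/|C|!$ if the entries of $H$ are distinct, and zero otherwise. For single photons, $\|\Lambda_C\|^2=w_C/|C|!$. For the one-mode clusters of squeezed inputs, $\|\Lambda_v\|^2=w_v/\mu$. In Eq.~(\ref{eq:WA}) we may replace $\tilde a_C$ by $\sum_H\Lambda_C(H)a_H$. This is an identity for one-mode clusters, and for single photons it follows from $a_i^2\Psi=0$.

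Next expand $\tilde b_C^\dagger=\sum_I\overline{U_C(I)}\,b_I^\dagger$, where $U_C(I)=\prod_sU_{v_si_s}$. Sort the terms by the set $D$ of positions whose label exceeds $N$ or is repeated in $I$, and by the pattern of coincidences on $D$. There are at most $K$ such types. Let $C'',I''$ be the restrictions to $D$, and let $C',I'$ be the restrictions to its complement. After symmetrizing over $I'$, a cluster factor of a given type has the coefficient
\begin{equation}
w_C^{-1/2}\;\overline{\Lambda_{C'}(I')}\;\overline{U_{C''}(I'')}\;\Lambda_C(H)\;\mathbf 1[I'\cap I''=\emptyset],
\tag{S4}
\end{equation}
with $I''$ restricted to its pattern. Each entry of $I'$ gives a leg $b_i^\dagger$, and each entry of $H$ gives a leg $a_i$.

We merge equal labels of $I''$ into one \emph{heavy} leg $(b_i^\dagger)^l$, for which $l\ge2$ or $i>N$. Every product of legs containing a heavy leg has zero expectation in $\Psi$. Indeed, all legs commute with $b_i^\dagger$, and $\Psi$ has no photon in $b_i$ for $i>N$. The case $l\ge2$ occurs only for single-photon inputs, where $b_i^2\Psi=0$.

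\emph{Step 2: cancellation of closed components.} Write the space of site $i$ as $\mathbb C\Omega_i\oplus\mathcal K_i$, where $\Omega=\bigotimes_i\Omega_i$ and $\mathcal K_i\perp\Omega_i$. Define a commutative product $\circ$ on it, with unit $\Omega_i$ and $\mathcal K_i\circ\mathcal K_i=0$, and take the tensor product over sites. The functional $\langle\Omega|\cdot\rangle$ is multiplicative for $\circ$.

For a set $B$ of labelled legs, let $\mathsf u(B)=R^\dagger(\prod_B\text{legs})R\,\Omega$, with the legs in the order of Eq.~(\ref{eq:WA}). For legs on one site, define cumulants $\kappa$ recursively by
\begin{equation}
\mathsf u(B)=\sum_{\{B_1,\dots,B_s\}}\kappa(B_1)\circ\dots\circ\kappa(B_s),
\tag{S5}
\end{equation}
where the sum is over partitions of $B$. Both $R$ and $\Omega$ factorize over sites. Hence Eq.~(S5) holds for every $B$ if we set $\kappa=0$ on blocks with unequal labels.

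For a block at site $i$, write $\kappa=\kappa^0\Omega+\kappa^1$ with $\kappa^1\in\mathcal K_i$. The scalar $\kappa^0$ is the ordinary joint cumulant of the legs in $\Psi$. It vanishes for a block containing a heavy leg. By parity, it also vanishes for a lone $a_i$ or $b_i^\dagger$. For all other blocks the label is at most $N$, and $\kappa^0$ does not depend on it.

Both $\kappa^0$ and $\kappa^1$, and their first $d+1$ derivatives in $\theta$, are bounded by $K$. To see this, note that each derivative of a single-site $\mathsf u(B)$ inserts a commutator with $b_i^\dagger a_i-a_i^\dagger b_i$. The resulting norms are bounded by photon-number moments of order $\mathrm{poly}(d)$ of $\varphi_0,\dots,\varphi_{d+2}$, which are at most $K$. Inverting Eq.~(S5) gives at most $K$ products of such vectors.

A \emph{diagram} on a set $A$ of factors consists of a type for each cluster, a partition of the legs into blocks, and a marking of each block as closed ($\kappa^0$) or open ($\kappa^1$). Its value is obtained by summing over one label per block. Then $\mathsf v(A)=R^\dagger W_A\Psi$ is the sum of all diagrams on $A$, and $\mathsf m(A)$ is the sum of those with no open block.

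Join each factor to the blocks that contain its legs. The value of a diagram factorizes over the connected components of this graph. Separating the components with no open block gives $\mathsf v=\mathsf m*\mathsf v^{\rm op}$, where $\mathsf v^{\rm op}$ sums the diagrams in which every component has an open block. Therefore $R^\dagger\mathcal W(\alpha)\Psi$ equals $\mathsf m^{-1}*\mathsf v=\mathsf v^{\rm op}$, evaluated on the full set of factors.

There are at most $K$ diagrams. Fix one that contributes to $\mathsf v^{\rm op}$, with $o$ open blocks. Its contribution to the sum over $\alpha$ is
\begin{equation*}
\Big(\prod_{\rm closed}\kappa^0\Big)\sum_{i_1,\dots,i_o}F(i_1,\dots,i_o)\;\kappa_1^1(i_1)\circ\dots\circ\kappa_o^1(i_o).
\end{equation*}
Here $F$ is the contraction of $T$ with the factor coefficients over $\alpha$ and the closed labels, and it does not depend on $\theta$. Terms with repeated labels vanish, and terms with different label sets are orthogonal. The contribution and its derivatives thus have norm at most $K\sqrt{o!}\,\|F\|$. It remains to prove $\|F\|\le K\|T\|$.

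\emph{Step 3: elimination of the factors.} Order the factors by decreasing graph distance from the open blocks. Each factor then has a leg in a block that is open or that also contains a leg of a later factor. Contract the factors into $T$ in this order, summing over the label of a closed block when its last factor is contracted. The intermediate array is indexed by the remaining $\alpha_f$ and by the labels of the \emph{live} blocks, meaning those that have been reached but not summed.

At a given step, the legs of the current factor are of three kinds. \emph{Outputs} lie in blocks that are live after the step. \emph{Inputs} lie in blocks that are live before the step but not after it. \emph{Internal} legs lie in closed blocks containing no leg of another factor. There is at least one output, and every heavy leg is an output.

The step is a composition of three maps. The first copies the label of each block that is about to be summed, once for each of its input legs, and is an isometry. The second contracts with the factor coefficient over $\alpha_f$, the inputs, and the internal labels, and gives each output its own new label. The third restricts to entries in which all labels belonging to the same live block agree, and does not increase the norm. It therefore suffices to bound the second map by $K$.

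\emph{Step 4: a single factor.} For a letter, the only leg is an output and the map is the identity. Now consider the coefficient (S4).

Each constraint $i\ne i'$ can be written as $1-\E\,\sigma_i\sigma_{i'}$, with independent random signs $\sigma_i$. At the cost of a factor $2^{d^2}$, we may thus replace the indicator by a product of signs, one for each leg. Signs on outputs do not change the norm. The other signs can be absorbed into the tensors $\Lambda$ without changing their norms or supports.

An internal block with one leg has $\kappa^0=0$. One with two legs from the same $\Lambda$ gives zero, because $\Lambda$ vanishes on repeated labels. Every internal block therefore joins one leg of $\overline{\Lambda_{C'}}$ to one leg of $\Lambda_C$.

Suppose first that $D\ne\emptyset$, and let $G(C,\cdot)$ be the incoming array. For fixed $C$, contract $G(C,\cdot)$, $\overline{\Lambda_{C'}}$, and $\Lambda_C/\sqrt{w_C}$. Each summed label joins two different tensors, so the result $G'(C,\cdot)$ has norm at most $K\sqrt{w_{C'}}\,\|G(C,\cdot)\|$. For fixed $C''$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:cluster}(i) give
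\begin{equation*}
\Big\|\sum_{C'}G'(C,\cdot)\Big\|^2\le K\Big(\sum_{C'}w_{C'}\Big)\sum_{C'}\|G(C,\cdot)\|^2\le K\sum_{C'}\|G(C,\cdot)\|^2 ,
\end{equation*}
where the sums run over the $C'$ for which $C$ is a cluster. The remaining sum over $C''$ against $\overline{U_{C''}(I'')}$ is a unitary map, followed by the restriction of $I''$ to its pattern. Hence the map has norm at most $K$.

If $D=\emptyset$, the coefficient is $\overline{\Lambda_C(I')}\Lambda_C(H)/\sqrt{w_C}$. By symmetry and conjugation, we may assume that the first entry $i$ of $H=(i,H')$ is an output. The Laplace expansion of the permanent gives
\begin{equation*}
\Lambda_C(i,H')=\frac1{|C|}\sum_{s=1}^{|C|}U_{v_si}\,\Lambda_{C\setminus s}(H')\,\mathbf 1[i\notin H'],
\end{equation*}
where $C\setminus s$ omits position $s$. For each $s$ the preceding argument applies, with $v_s$ in place of $C''$, with $\Lambda_{C\setminus s}$ in place of $\overline{\Lambda_{C'}}$, and with $\overline{\Lambda_C}/\sqrt{w_C}$ as the normalized tensor.

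There are $\mathrm{poly}(d)$ factors, and each step has norm at most $K$. Hence $\|F\|\le K\|T\|$, which proves Lemma~\ref{lem:wick}.

\end{document}
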